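\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{oq}{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}

\title{Unconditional Hardness of Halfspace Range Searching\\ and Approximate Similarity Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove polynomial lower bounds for weighted halfspace range searching with no complexity assumption. For every dimension $d\ge2$ and every $\eta>0$, a data structure for $N$ points in $\R^d$ that uses space $N^{d-\eta}$ needs query time $N^{\Omega(1)}$. The exponent $d$ is optimal, since space $O(N^d)$ allows logarithmic query time. The bound holds in the group model with unrestricted coefficients, and on the real RAM with randomization and unlimited preprocessing time. To our knowledge, no superlogarithmic bound was known in these models in any fixed dimension, even for linear space.

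Our hard instances carry a distributed PCP, so the lower bound survives a gap. Polynomial space forces polynomial query time for the weighted counting versions of {\bf Subset Query} and {\bf Maximum Inner Product Search}, even with a similarity gap of $2^{(\log N)^{1-o(1)}}$. For the weighted counting version of {\bf $(1+\eps)$-Approximate Near Neighbor}, subpolynomial query time requires space $N^{(1/\eps)^{\Omega(1)}}$.

The proof combines OpenAI's recent spectral plane theorem for tensors with the non-rigidity of the Walsh--Hadamard matrix and with grids in number fields.
\end{abstract}

\section{Introduction}

Abboud, Rubinstein and Williams~\cite{ARW17} introduced distributed PCPs to explain why similarity search stays hard when approximation is allowed. One of their conclusions concerns data structures. After polynomial preprocessing of $N$ vectors, no query algorithm running in time $N^{1-\eps}$ can approximate the largest inner product with a query vector, even within a factor $2^{(\log N)^{1-o(1)}}$. Rubinstein~\cite{Rub18} extended their method to $(1+\eps)$-approximate nearest neighbors.

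These theorems assume the Strong Exponential Time Hypothesis (SETH), which was refuted in October 2026~\cite{OpeETH,Cla26}. The reductions can still start from Orthogonal Vectors conjectures~\cite{Rub18,Che18}, but that replaces one unproved assumption by another. We ask how much of the hardness can be proved outright. We begin with the counting form of inner product search.

\begin{defn}[The {\sc Halfspace-Sum} Problem]
Preprocess points $p_1,\dots,p_N\in\R^d$ with weights $w_1,\dots,w_N\in\R$ so that, given $q\in\R^d$ and $\tau\in\R$, one can return the sum of $w_i$ over all $i$ with $\langle p_i,q\rangle\ge\tau$.
\end{defn}

For fixed $d$ this is halfspace range searching, a basic problem of computational geometry (see the survey~\cite{Aga17}). Space $O(N^d)$ gives query time $O(\log N)$~\cite{Cha93}, and space $S$ between $N$ and $N^d$ gives query time about $N/S^{1/d}$~\cite{Mat93}. Polynomial lower bounds have long been known for data structures that may add weights but not subtract them~\cite{Cha89,BCP93}. With subtraction allowed (the \emph{group model}), the known bounds are at most logarithmic. Dvir, Golovnev and Weinstein~\cite{DGW19} gave a reason: substantially better bounds would yield new constructions of rigid matrices.

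\begin{oq}\label{oq:main}
Can {\sc Halfspace-Sum} be solved with near-linear space and polylogarithmic query time when subtraction is allowed? Can it be done in the plane?
\end{oq}

We answer Open Question~\ref{oq:main} negatively, and determine the exact exponent of the space needed for fast queries in every dimension $d\ge 2$. We then derive hardness for approximate similarity counting in high dimension.

\subsection{Lower bounds without a hypothesis}

Once the points are fixed, range searching is described by a $0/1$ matrix $M$ with a row for each query and a column for each point. A data structure with space $S$ and query time $t$ gives a factorization $M=AB$, where $A$ has $S$ columns and at most $t$ nonzero entries per row. Rank cannot rule this out, because $M$ has rank at most $N\le S$. We need a measure that notices that each probe depends on the query only through a coefficient and an address of $\log S$ bits.

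\subsubsection*{Charging for addresses}
The \emph{spectral plane} of OpenAI~\cite{OpeFlat} assigns a cost to a tensor whose indices are placed at points of the Euclidean plane. Roughly, carrying one bit over one unit of distance costs one unit. Given a function $F(x,y)$ of two $n$-bit strings, carry $x$ along the left side of a thin rectangle and $y$ along the right side, and multiply by $F(x,y)$. One way to do this is to divert both strings to the center. For $H(x,y)=(-1)^{x\cdot y}$, nothing cheaper is possible.

Now suppose that $x$ is a query, $y$ selects the weights, and $F(x,y)$ is the result of a single probe. Then only the address has to visit the center, and the remaining $n-\log S$ bits of $x$ can go straight. This saves a constant times $n-\log S$. Adding $t$ tensors raises the cost by only $O(\log t)$, so $H$ is not a sum of few probes.

We cannot apply this directly, since $H$ has rank $2^n$ and our problems have rank $N\ll2^n$. But $H$ is not rigid~\cite{AW17}: each of its columns agrees with a low-degree polynomial outside an exponentially small fraction of its entries. The exceptional entries are also cheap in the plane. Hence every matrix whose columns span the low-degree polynomials is hard.

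\subsubsection*{A distributed PCP over a number field}
It remains to write low-degree polynomials in terms of point--hyperplane incidences, with almost no waste. We pack $x$ into $d$ algebraic integers $X_1,\dots,X_d$, using a field of large degree in which one fixed prime splits completely. For suitable small $Y_1,\dots,Y_{d-1}$, the single number
\[ V=X_1Y_1+\dots+X_{d-1}Y_{d-1}+X_d \]
determines a chosen sparse Fourier character of $x$. Our data points are the tuples $(Y,V)$, and $x$ is a hyperplane.

In the language of~\cite{AW09,ARW17}, Alice holds $X$, Bob holds $Y$, and Merlin claims the value $V$. A false claim differs from the truth by a nonzero algebraic integer. Such an integer is large in a constant fraction of the real embeddings, so testing a random embedding gives the gap. Merlin has exactly one correct message, so counts are preserved.

\subsection{Our results}

Throughout, a \emph{data structure} is either a linear data structure, which includes the group model, or a real-RAM data structure, possibly randomized. Preprocessing time is unlimited, and query time counts only the memory cells read. Section~\ref{sec:prelim} gives the definitions.

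\paragraph{Halfspace Range Searching}
Our main theorem says that subpolynomial query time requires essentially as much space as a table of all answers.

\begin{thm}\label{thm:half}
For every $d\ge2$ and $\eta>0$ there is $\delta>0$ with the following property. For all large $N$ there is a set of at most $N$ points in $\R^d$, with $O(\log N)$-bit coordinates, on which every data structure for {\sc Halfspace-Sum} with space $N^{d-\eta}$ has query time at least $N^\delta$.
\end{thm}

In particular, halfplane queries need polynomial time even with space $N^{1.99}$. The theorem also applies to simplex range searching, since on a bounded set a halfspace can be replaced by a large simplex.

\paragraph{Max Inner Product and Subset Queries}
In high dimension we obtain a lower bound against any polynomial space, with the same gap as in~\cite{ARW17}.

\begin{thm}\label{thm:subset}
For every $C\ge1$ there is $\delta>0$ with the following property. For all large $N$ there are at most $N$ data sets of a common size $k$, and $N^{O(1)}$ query sets, in a universe of size $N^{o(1)}$, such that each query set $a$ and data set $b$ satisfy one of:
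\begin{description}
\item[Completeness] $b\subseteq a$; or
\item[Soundness] $|a\cap b|\le k/2^{(\log N)^{1-o(1)}}$.
\end{description}
Every data structure with space $N^C$ that returns the total weight of the data sets contained in the query has query time at least $N^\delta$.
\end{thm}

Viewing sets as $0/1$ vectors, the task is to sum the weights of the vectors that have large inner product with the query, when all other inner products are far smaller.

\paragraph{Approximate Near Neighbors}
In {\sc $(1+\eps)$-Ball-Sum} a radius $r$ is fixed. The answer to a query $q$ is the total weight of some set that includes all points within Euclidean distance $r$ of $q$, and no point farther than $(1+\eps)r$. Dimension reduction and table lookup~\cite{IM98} give fast queries with space $N^{\mathrm{poly}(1/\eps)}$. The polynomial in the exponent is necessary.

\begin{thm}\label{thm:ann}
There is $c>0$ such that for every small enough $\eps>0$ there is $\delta>0$ with the following property. For all large $N$, every data structure for {\sc $(1+\eps)$-Ball-Sum} on at most $N$ points in dimension $O_\eps(\log N)$ with space $N^{(1/\eps)^c}$ has query time at least $N^\delta$.
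\end{thm}

\paragraph{Low-Degree Polynomials}
All three results rest on the following tradeoff.

\begin{thm}\label{thm:poly}
Let $1\le D\le n$. Let $M$ be a complex matrix with rows indexed by $\{0,1\}^n$, whose column span contains all polynomials of degree at most $D$. If $M=AB$, where $A$ has $S$ columns and at most $t$ nonzero entries in each row, then
\[ t\ \ge\ \frac14\left(\frac{2^n}{S}\right)^{(D/n)^2/60}. \]
\end{thm}

\subsection{Related work}

Cell sampling gives logarithmic lower bounds for static data structures with linear space (e.g.~\cite{Lar12}). P\u{a}tra\c{s}cu~\cite{Pat07} proved an $\Omega(\log N/\log\log N)$ bound for orthogonal range counting in the group model. Larsen~\cite{Lar14} proved polynomial bounds for \emph{dynamic} range searching in the group model, when the coefficients are bounded. The closest static result is by Golovnev, Posobin, Regev and Weinstein~\cite{GPRW20}. They prove a polynomial bound in the group model for linear space, with ranges that are convex polygons with a growing number of sides.

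The spectral plane is a deep recent result, at present available as a preprint, and we use it as a black box (Theorem~\ref{thm:plane}). Cao, Qi and Wang~\cite{CQW26} and Kominers and Thaler~\cite{KT26} used it to prove rigidity bounds for $H$. Wunderlich~\cite{Wun26} extended their approach to sign representations. We take the placement of a diagonal operator on a rectangle, and the bound for sparse matrices (Lemma~\ref{lem:sparse}), from~\cite{Wun26}, which builds on~\cite{KT26}. Our Theorem~\ref{thm:gate} may be a case of OpenAI's character-table formula, which is used in~\cite{CQW26,KT26}; we prove it directly. The new step is Lemma~\ref{lem:probe}, which charges a probe for its address.

Codes from number fields go back to Lenstra~\cite{Len86} and Guruswami~\cite{Gur03}. Chen~\cite{Che18}, and then Saha, Xu and Ye~\cite{SXY26}, reduced Orthogonal Vectors to incidence problems in very low dimension. The idea of using number fields for such a reduction is from~\cite{SXY26}. Our point set is a number-field version of the unbalanced grid of Elekes~\cite{Ele02}, and this choice gives the exact exponent $d$.

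\subsection{Discussion}

Our theorems do not recover everything that SETH implied. They concern weighted counting in algebraic models, and their exponents $\delta$ are small.

\paragraph{The query exponent}
The proof of Theorem~\ref{thm:half} gives $\delta=\mathrm{poly}(\eta/d)$, while the upper bound has exponent $\eta/d$. In high dimension one expects nearly linear query time to be necessary.

\begin{oq}
Does Theorem~\ref{thm:subset} hold for every $\delta<1$?
\end{oq}

\paragraph{Decision problems and discrete computation}
We use real weights to linearize a data structure. This step fails on the word RAM, where non-algebraic operations are known to be useful~\cite{KU11}. It also says nothing about deciding whether a range is empty.

\begin{oq}
Is there a polynomial cell-probe lower bound for halfspace range counting, or for approximate inner product search?
\end{oq}

\section{Preliminaries}\label{sec:prelim}

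Logarithms are to base two, and $[n]=\{1,\dots,n\}$.

\paragraph{Data structures}
Fix the points and a finite set of $Q$ queries. The answers to the queries form the vector $Mw$, where $M\in\{0,1\}^{Q\times N}$ and $w\in\R^N$ is the weight vector.

A \emph{linear data structure} for $M$ with space $S$ and query time $t$ is a factorization $M=AB$ over $\C$, where $A$ has $S$ columns and at most $t$ nonzero entries per row. It stores $Bw$. The group model is the case where $A$ and $B$ are integer matrices.

A \emph{real-RAM data structure} consists of terminating programs that use real constants, the operations $+,-,\times,\div$, comparisons, the floor function and indirect addressing. The programs may depend arbitrarily on $M$. The preprocessing program reads $w$ and fills $S$ memory cells with reals. The query program reads at most $t$ of these cells, adaptively, and has no other access to $w$. In a \emph{randomized} data structure both programs may toss coins, and for every $w$ each answer is correct with probability at least $2/3$.

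The following linearization argument is standard.

\begin{lem}\label{lem:linear}
A randomized real-RAM data structure for $M$ with space $S$ and query time $t$ yields a linear one with space $O(S\log Q)$ and query time $O(t\log Q)$.
\end{lem}

\begin{proof}
Take $O(\log Q)$ independent copies and return the majority answer. Then for every $w$, some finite sequence of coin tosses makes all $Q$ answers correct.

A \emph{trace} lists the outcomes of all coin tosses, comparisons and floor operations, and all addresses used, in the preprocessing and in the $Q$ queries. There are countably many traces. For each trace, the vectors $w$ that follow it and receive only correct answers form a semialgebraic set. These sets cover $\R^N$, so one of them contains an open ball.

On this ball each cell holds a differentiable function of $w$. Each answer is computed from a fixed set of $O(t\log Q)$ cells by a fixed sequence of arithmetic operations, with no division by zero. Differentiate at the center of the ball. By the chain rule, each row of $M$ is a linear combination of the gradients of the cells that its query reads. Take the gradients of all cells as the rows of $B$.
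\end{proof}

\paragraph{The spectral plane}
A \emph{planar tensor} is an element of $\bigotimes_{z\in Z}V_z$, where $Z\subset\R^2$ is a finite set of \emph{sites} and each $V_z$ is a finite-dimensional complex vector space. In a tensor product of planar tensors, factors at the same site are grouped together. One-dimensional factors may be added or dropped.

We write $T\ge T'$ if $T'$ is obtained from $T$ by applying a linear map at each site. Such \emph{local maps} can copy basis labels, multiply by any function of the labels at a site, and contract two indices at a site.

A \emph{shared label} with $a$ values on a set $Z$ is the tensor $\sum_{i\in[a]}\bigotimes_{z\in Z}\ket{i}$. A shared label on two sites is a \emph{wire}. Let $\Delta(Z)$ be half the perimeter of the convex hull of $Z$.

\begin{thm}[Spectral plane; OpenAI~\cite{OpeFlat}]\label{thm:plane}
There is a function $\Phi$ from planar tensors to $\R\cup\{-\infty\}$ with the following properties.
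\begin{enumerate}
\item[(a)] A tensor product of wires, where wire $i$ has Euclidean length $\ell_i$ and $a_i$ values, has $\Phi$ equal to $\sum_i\ell_i\log a_i$.
\item[(b)] $\Phi(T\otimes T')\le\Phi(T)+\Phi(T')$.
\item[(c)] If $T\ge T'$, then $\Phi(T)\ge\Phi(T')$.
\item[(d)] If $T_1,\dots,T_a$ lie in the same space $\bigotimes_{z\in Z}V_z$ and $\Delta(Z)>0$, then
\[ \Phi(T_1+\dots+T_a)\le\max_i\Phi(T_i)+\Delta(Z)\log a. \]
\end{enumerate}
\end{thm}

We take this formulation from~\cite[Section~3]{Wun26}, which refers to Theorems~5.8 and~8.1 of OpenAI's preprint. Property~(a) combines the value of a single wire with the additivity of each spectral value under tensor products. We call $\Phi(T)$ the \emph{cost} of $T$.

A tensor that is a product over its sites costs at most $0$, by (a) and (c). So (d) gives
\begin{equation}\label{eq:label}
\Phi(\text{a shared label with $a$ values on $Z$})\le\Delta(Z)\log a.
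\end{equation}

\paragraph{Number fields}
Let $K$ be a totally real field of degree $m$, with ring of integers $\OK$ and embeddings $\sigma_1,\dots,\sigma_m:K\to\R$. The \emph{height} of $z\in K$ is $\max_j|\sigma_j(z)|$. The \emph{root discriminant} is $|\mathrm{disc}\,K|^{1/m}$. Every nonzero $z\in\OK$ satisfies
\begin{equation}\label{eq:norm}
\prod_{j=1}^m|\sigma_j(z)|\ge1.
\end{equation}

\begin{thm}[Class field towers; \cite{GS64}, see {\cite[Section 5]{TV02}}]\label{thm:tower}
There are constants $\rho\ge1$ and $b_*\ge 2$ such that every integer $b\ge b_*$ has a prime $2^b<p<2^{b+1}$ with the following property. For every power of two $m\ge2$, there is a totally real field of degree $m$ and root discriminant $\rho$ in which $p$ splits completely.
\end{thm}

To get this form, fix a real quadratic field with twelve ramified primes. For any $p$ that splits in it, the Golod--Shafarevich criterion gives an infinite unramified tower of totally real $2$-extensions in which $p$ splits completely. Every large dyadic interval contains such a $p$, by the prime number theorem for arithmetic progressions.

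\section{The cost of the inner product gate}\label{sec:gate}

Fix a width $0<\theta\le1$. A \emph{box} is a translate of the rectangle $[0,\theta]\times[0,1]$. For $F:\{0,1\}^n\times\{0,1\}^n\to\C$, the \emph{gate} of $F$ is the diagonal operator
\[ G(F):\ \ket{x,y}\mapsto F(x,y)\ket{x,y}. \]
We place it on a box as a planar tensor. The input indices are at the two lower corners and the output indices at the two upper corners, with $x$ on the left and $y$ on the right.

Let $H_n(x,y)=(-1)^{x\cdot y}$, and put
\[ \lambda=\frac{1+\sqrt{1+\theta^2}}{2}. \]
This is the value of $\Delta$ on the triangle formed by a vertical side of a box and its center.

\begin{thm}\label{thm:gate}
If $\Phi(G(H_n))\le U$ on every box, then $U\ge2\lambda n$.
\end{thm}

\begin{proof}
For even $L$, we turn $L^2$ gates and some short wires into straight wires of total length $2\lambda L^2$. We describe the construction for $n=1$. Since $G(H_n)=G(H_1)^{\otimes n}$, taking $n$ copies handles the general case. We use the standard Jordan--Wigner operators (see~\cite{BK02}).

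\subsubsection*{One gate}
Take $2L$ qubits with Pauli matrices $\mathsf X_j,\mathsf Y_j,\mathsf Z_j$, and set
\[ \alpha_j=\mathsf Z_1\cdots\mathsf Z_{j-1}\mathsf X_j,\qquad \beta_j=\mathsf Z_1\cdots\mathsf Z_{j-1}\mathsf Y_j. \]
These $4L$ operators square to the identity, anticommute in pairs, and generate the full matrix algebra. If $g,g'$ are two of them, conjugation by the unitary $(I+gg')/\sqrt2$ exchanges $g$ and $g'$ up to signs, and fixes the others.

In particular, $\alpha_j$ and $\alpha_{j+1}$ are exchanged up to signs by
\[ E_j=(I+\alpha_j\alpha_{j+1})/\sqrt2=(I-\mathrm i\,\mathsf Y_j\mathsf X_{j+1})/\sqrt2. \]
This operator acts only on qubits $j$ and $j+1$. In the eigenbases of $\mathsf Y_j$ and $\mathsf X_{j+1}$ it is diagonal, with entries $e^{-\pi\mathrm i/4}\,\mathrm i^x\,\mathrm i^y(-1)^{xy}$ for $x,y\in\{0,1\}$. So $E_j$ is obtained from $G(H_1)$ by local maps.

\subsubsection*{The circuit}
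For each $j\in[2L-1]$, apply $E_j$ at the times
\[ \tau=|j-L|+1,\quad |j-L|+3,\quad\dots,\quad 2L-1-|j-L|. \]
Place the copy applied at time $\tau$ on the box $[j\theta,(j+1)\theta]\times[\tau-1,\tau]$. There are $L^2$ gates, arranged in a diamond.

Let $h_j=L-j$ for $j\le L$, and $h_j=j-L-1$ for $j>L$. Qubit $j$ takes part in exactly one gate at each time from $h_j+1$ to $2L-1-h_j$. So its consecutive gates meet at common sites, and composing them is a local contraction. The resulting operator $W$ has input $j$ at $(j\theta,h_j)$ and output $j$ at $(j\theta,2L-1-h_j)$.

For $j\le L$, the gates $E_{j+r}$ at times $L-j+1+r$, for $0\le r<L$, carry $\alpha_j$ to position $j+L$. It arrives just as qubit $j+L$ leaves the circuit. Symmetrically, for $j>L$ the operator $\alpha_j$ is carried to position $j-L$. So conjugation by $W$ sends $\alpha_j$ to $\pm\alpha_{j+L}$, with indices modulo $2L$, and fixes every $\beta_j$.

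\subsubsection*{Extracting wires}
Let $J=\prod_{i=1}^L(I+\beta_{2i-1}\alpha_{2i})/\sqrt2$ and $W'=JWJ^{-1}$. The $i$-th factor of $J$ acts only on qubits $2i-1$ and $2i$, and is a sum of two product operators. So it can be applied at the inputs or the outputs using one wire with two values and length at most $2$. These wires cost $O(L)$ in total.

Define a permutation of $[2L]$ by $\pi(j)=j+L$ (modulo $2L$) for odd $j$, and $\pi(j)=j$ for even $j$. Recall that $L$ is even and that $J$ exchanges $\beta_{2i-1}$ with $\alpha_{2i}$ up to signs. Hence conjugation by $W'$ sends
\[ \alpha_j\mapsto\pm\alpha_{\pi(j)},\qquad\beta_j\mapsto\pm\beta_{\pi(j)}\qquad\text{for all }j. \]

For $z\in\{0,1\}^{2L}$, define $z'$ by $z'_{\pi(j)}=z_j$. Let $\mathrm{inv}(z)$ count the pairs $j<j'$ with $z_j=z_{j'}=1$ and $\pi(j)>\pi(j')$. Put
\[ \Pi\ket z=(-1)^{\mathrm{inv}(z)}\ket{z'}. \]
The vector $\ket z$ is the increasing product of the operators $(\alpha_j-\mathrm i\beta_j)/2$ with $z_j=1$, applied to $\ket{0\cdots0}$. The map $\Pi$ replaces each index $j$ in this product by $\pi(j)$. So conjugation by $\Pi$ sends $\alpha_j$ to $\alpha_{\pi(j)}$ and $\beta_j$ to $\beta_{\pi(j)}$.

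It follows that $\Pi^{-1}W'$ commutes or anticommutes with each generator. Every such sign pattern is realized by a Pauli string, and only scalars commute with all the generators. So $\Pi^{-1}W'$ is a scalar multiple of a Pauli string, and $\Pi$ is obtained from $W'$ by local maps.

Finally we remove the sign. Let $\psi(z)=\sum z_ez_j$, summed over even $e$ and odd $j$ with $e<j$. An even $e$ and an odd $j$ form an inversion exactly when $e$ lies between $j$ and $\pi(j)$. Two odd indices form one exactly when they lie in different halves. Therefore
\[ \mathrm{inv}(z)\equiv\psi(z)+\psi(z')+\Big(\sum_{\text{odd }j\le L}z_j\Big)\Big(\sum_{\text{odd }j>L}z_j\Big)\pmod 2. \]
The sign given by each of the three terms can be applied in one left-to-right scan of the inputs or of the outputs, passing a single running parity from site to site. So we can cancel the sign with further wires of total cost $O(L)$. What remains is a wire from input $j$ to output $\pi(j)$, for every $j$.

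\subsubsection*{Analysis}
Each of the $L$ odd wires has length $L\sqrt{1+\theta^2}$. The even wires are vertical, with total length
\[ \sum_{\text{even }j\le L}(2j-1)+\sum_{\text{even }j>L}(4L-2j+1)=L^2. \]
The total length is thus $2\lambda L^2$. Taking $n$ copies of the construction, properties (a)--(c) give $L^2U+O(nL)\ge2\lambda nL^2$. Let $L\to\infty$.
\end{proof}

\section{A lower bound for low-degree polynomials}\label{sec:poly}

In this section we prove Theorem~\ref{thm:poly}. We first bound the costs of two kinds of gates. Both bounds hold on every box.

\begin{lem}[One probe]\label{lem:probe}
Let $0\le s\le n$ be an integer. Suppose $F(x,y)=c(x)\,g(\pi(x),y)$, where $\pi:\{0,1\}^n\to[2^s]$ and the functions $c$ and $g$ are arbitrary. Then
\[ \Phi(G(F))\le(n-s)+\lambda(s+1)+\lambda n. \]
\end{lem}

\begin{proof}
Cut each fiber of $\pi$ into pieces of size $2^{n-s}$ and at most one smaller piece. There are at most $2^{s+1}$ pieces. Encode $x$ as a pair $(u,v)$, where $u$ names its piece and $v\in[2^{n-s}]$ is its position in the piece. Then $u$ determines $\pi(x)$; call this address $\pi_u$.

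Take the product of three tensors:
\begin{itemize}
\item a wire for $v$ between the two left corners;
\item a shared label for $u$ on the two left corners and the center;
\item a shared label for $y$ on the two right corners and the center.
\end{itemize}
By (a), (b) and \eqref{eq:label}, its cost is at most the claimed bound.

At the center, apply the linear functional $\ket{u,y}\mapsto g(\pi_u,y)$. At each left corner, map $\ket{u,v}$ to $\ket x$ if $(u,v)$ encodes $x$, and to zero if it encodes no string. At one of these corners, also multiply by $c(x)$. The result is $G(F)$, so (c) applies.
\end{proof}

\begin{lem}[Sparse matrices; cf.\ {\cite[Section 5.2]{Wun26}}]\label{lem:sparse}
If $F$ has at most $a$ nonzero entries, where $a\ge1$, then $\Phi(G(F))\le\frac12\log a+n+2n\theta^2$.
\end{lem}

\begin{proof}
We may assume $F\ne0$. Take the points at heights $1/4$ and $3/4$ on the vertical axis of the box. Join them by a wire whose values are the pairs $(x,y)$ in the support of $F$. Join each of the two points to its two nearest corners by wires with $2^n$ values.

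At each of the two points, apply the functional that checks that the pair on the vertical wire agrees with the labels $x$ and $y$ on the other two wires. At one of them, also multiply by $F(x,y)$. This gives $G(F)$, at cost at most
\[ \tfrac12\log a+4n\sqrt{\tfrac1{16}+\tfrac{\theta^2}4}\le\tfrac12\log a+n(1+2\theta^2).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We have $t\ge1$ because $M\ne0$, so we may assume $S\le2^n$. Put $s=\lceil\log S\rceil$ and $\theta=D/(3n)$.

\subsubsection*{Approximating $H_n$}
We use the interpolation argument of Alman and Williams~\cite{AW17}. Fix $y$, and let $|y|$ be its Hamming weight. At most $D+1$ integers $j$ satisfy $|j-|y|/2|\le D/2$. Let $f_y$ be a univariate polynomial of degree at most $D$ that equals $(-1)^j$ at all of them. Taking $x\cdot y$ over the integers, write
\[ H_n(x,y)=f_y(x\cdot y)+F_0(x,y). \]
By Hoeffding's inequality, $F_0$ has at most $2^{2n+1}e^{-D^2/(2n)}$ nonzero entries. Lemma~\ref{lem:sparse} gives
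\begin{equation}\label{eq:error}
\Phi(G(F_0))\le2n+\frac12-\frac{\log e}{4}\cdot\frac{D^2}{n}+\frac29\cdot\frac{D^2}{n}\le2n+1.
\end{equation}

\subsubsection*{Using the data structure}
The function $x\mapsto f_y(x\cdot y)$ has degree at most $D$. It lies in the column span of $M$, and hence in that of $A$. Write it as $Ag_y$ with $g_y\in\C^S$. List the nonzero entries of row $x$ of $A$ as $c_1(x),\dots,c_t(x)$, in columns $\pi_1(x),\dots,\pi_t(x)$, padding with zeros if necessary. Then
\[ H_n=F_0+F_1+\dots+F_t,\qquad\text{where }F_i(x,y)=c_i(x)\,g_y(\pi_i(x))\text{ for }i\ge1. \]
Lemma~\ref{lem:probe} applies to $F_1,\dots,F_t$. Its bound is at least $2n+1$, so by \eqref{eq:error} it covers $F_0$ too. The corners of a box have $\Delta=1+\theta$. By (d), on every box,
\[ \Phi(G(H_n))\le(n-s)+\lambda(s+1)+\lambda n+(1+\theta)\log(t+1). \]

\subsubsection*{Analysis}
By Theorem~\ref{thm:gate}, the right-hand side is at least $2\lambda n$. Therefore
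\[ (1+\theta)\log(t+1)\ge(\lambda-1)(n-s)-\lambda\ge(\lambda-1)\log\frac{2^n}{S}-(2\lambda-1). \]
Since $\theta\le1/3$, we have $1+\theta\le4/3$, $\lambda-1\ge\theta^2/5$ and $2\lambda-1\le4/3$. Hence
\[ \log(t+1)\ge\frac{3\theta^2}{20}\log\frac{2^n}{S}-1=\frac{(D/n)^2}{60}\log\frac{2^n}{S}-1. \]
The theorem follows because $t+1\le2t$.
\end{proof}

\section{Arithmetic-Incidences}\label{sec:inc}

All our applications go through one intermediate problem. It plays the role that {\sc PCP-Vectors} plays in~\cite{ARW17}.

\begin{defn}[{\sc Arithmetic-Incidences}]
An instance of dimension $d$ and height $h$ over a totally real field $K$ consists of \emph{points} $(Y,V)\in\OK^{d-1}\times\OK$ and \emph{queries} $X\in\OK^d$. Write
\[ \ell_X(Y)=X_1Y_1+\dots+X_{d-1}Y_{d-1}+X_d. \]
We require that all coordinates of points and queries, and all the values $\ell_X(Y)$, have height at most $h$. The \emph{incidence matrix} has a $1$ in row $X$ and column $(Y,V)$ if $\ell_X(Y)=V$, and a $0$ otherwise.
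\end{defn}

\begin{thm}\label{thm:inc}
For every $d\ge2$ and $0<\eta\le d/2$, there are $\delta>0$ and $1\le h\le d^{O(d/\eta)}$ with the following property. For all large $N$ there is an instance of dimension $d$ and height $h$, over a field of degree $m=O(\log N)$, with at most $N$ points and at most $N^d$ queries, whose incidence matrix has no linear data structure with space $N^{d-\eta}$ and query time $N^\delta$.
\end{thm}

We need a count of the small algebraic integers, and small representatives for residue classes.

\begin{lem}\label{lem:lattice}
Let $K$ be totally real, with degree $m$ and root discriminant $\rho$.
\begin{enumerate}
\item At most $(2h+1)^m$ elements of $\OK$ have height at most $h$.
\item If $\mathfrak a\subseteq\OK$ is an ideal of norm $\nu^m>0$, then every class in $\OK/\mathfrak a$ has a representative of height at most $5\rho\nu$.
\end{enumerate}
\end{lem}

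\begin{proof}
Embed $K$ in $\R^m$ by $(\sigma_1,\dots,\sigma_m)$. By \eqref{eq:norm}, a half-open unit cube contains at most one element of $\OK$. This proves the first part.

For the second part, put $\mu=\rho\nu$ and $R=5\mu$. The dual lattice $\mathfrak a^*$ is the inverse of the product of $\mathfrak a$ and the different, a fractional ideal of norm $\mu^{-m}$. So every nonzero $\xi\in\mathfrak a^*$ has $\prod_j|\xi_j|\ge\mu^{-m}$. In particular, a half-open cube of side $1/\mu$ contains at most one point of $\mathfrak a^*$.

Let $f$ be the density of a sum of four independent uniform points of $[-R/4,R/4]^m$. It is continuous and supported in $[-R,R]^m$. Its Fourier transform satisfies $\hat f(0)=1$ and
\[ |\hat f(\xi)|\le\prod_j\min\{1,(R|\xi_j|)^{-4}\}. \]
For $u>0$ we have $\min\{1,u^{-4}\}\le u^{-1}\min\{1,u^{-3}\}$. Hence every nonzero $\xi\in\mathfrak a^*$ satisfies
\[ |\hat f(\xi)|\le5^{-m}\prod_j\min\{1,(\mu|\xi_j|)^{-3}\}. \]
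Summing over the cubes of the grid with side $1/\mu$ gives
\[ \sum_{\xi\in\mathfrak a^*\setminus\{0\}}|\hat f(\xi)|\le5^{-m}\Big(2+2\sum_{i\ge1}i^{-3}\Big)^m<1. \]
By Poisson summation, $\sum_{a\in\mathfrak a}f(z+a)>0$ for every $z\in\R^m$. So every coset of $\mathfrak a$ meets $[-R,R]^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
Take $b$, $p$, $m$ and $K$ as in Theorem~\ref{thm:tower}, with $m\ge db$. We choose $b$ and $m$ at the end. Write $p\OK=\mathfrak p_1\cdots\mathfrak p_m$, where each $\OK/\mathfrak p_j$ is $\F_p$. Put
\[ n=dbm,\qquad D=\lfloor m/(db)\rfloor. \]

\subsubsection*{The queries}
View $x\in\{0,1\}^n$ as a $d\times m$ array of integers $x_{ij}\in\{0,\dots,2^b-1\}\subset\F_p$. By the Chinese remainder theorem and Lemma~\ref{lem:lattice}, there are $X_1,\dots,X_d\in\OK$ of height at most $5\rho p$ with
\[ X_i\equiv x_{ij}\pmod{\mathfrak p_j}\qquad\text{for all }i,j. \]
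Fix one such query $X(x)$ for each $x$.

\subsubsection*{The points}
Consider a set $J\subseteq[m]$ of size $D$, and residues $y_{ij}\in\F_p$ for $i\in[d-1]$ and $j\in J$. The ideal $\prod_{j\in J}\mathfrak p_j$ has norm $p^D$, and $p^{D/m}\le p^{1/(2b)}\le2$. So there are $Y_1,\dots,Y_{d-1}\in\OK$ of height at most $10\rho$ with
\[ Y_i\equiv y_{ij}\pmod{\mathfrak p_j}\qquad\text{for all }i\in[d-1],\ j\in J. \]
Fix one such tuple $Y$ for each choice of $J$ and $(y_{ij})$. There are at most $2^mp^{dD}\le8^m$ tuples.

Every value $\ell_X(Y)$ has height at most $50\rho^2dp$. Our points are all the pairs $(Y,V)$ in which $Y$ is one of the fixed tuples and $V\in\OK$ has height at most $50\rho^2dp$. By Lemma~\ref{lem:lattice}, there are at most $(c_0dp)^m$ points, where $c_0=1000\rho^2$.

\subsubsection*{The column span}
Fix one of the tuples $Y$. For every $x$, exactly one point $(Y,V)$ is incident to $X(x)$. So every function of $\ell_{X(x)}(Y)$ lies in the column span of the incidence matrix. We deduce that the span contains all monomials of degree at most $D$ in the bits of $x$.

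Such a monomial has the form $\prod_{j\in J}f_j(x_{1j},\dots,x_{dj})$ for some $J$ of size $D$. The residue $p-1$ never occurs as an entry $x_{ij}$. Using this spare residue, extend each $f_j$ to $\F_p^d$ so that it sums to zero along every line in the direction of the last coordinate. Then every Fourier character of $f_j$ has nonzero frequency in the last coordinate. So $f_j$ is a linear combination of functions
\[ \omega^{\kappa_j(y_{1j}x_{1j}+\dots+y_{d-1,j}x_{d-1,j}+x_{dj})}, \]
where $\omega=e^{2\pi\mathrm i/p}$, $\kappa_j\in\F_p\setminus\{0\}$ and $y_{ij}\in\F_p$.

Expand the product over $j\in J$ and consider one term. Let $Y$ be the tuple fixed for $J$ and for the residues $(y_{ij})$ of this term. The expression in parentheses is the residue of $\ell_{X(x)}(Y)$ modulo $\mathfrak p_j$. So the term is a function of $\ell_{X(x)}(Y)$, as required.

\subsubsection*{Parameters}
Put $\gamma=\log(c_0d)+2$ and $b_0=\max\{b_*,\lceil2d\gamma/\eta\rceil\}$. Note that $\gamma\le b_0=O((d/\eta)\log d)$. Given a large $N$, choose a power of two $m$ with $2b_0\le(\log N)/m<4b_0$, and let
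\[ b=\lfloor(\log N)/m-\gamma+1\rfloor. \]
Then $b_0\le b\le4b_0$, and $m\ge db$ for large $N$. We also have
\[ (c_0dp)^m\le N\le2^{(b+\gamma)m}\le2^{2bm}. \]
So there are at most $N$ points and $2^n\le N^d$ queries. The height is at most $h=50\rho^2d\,2^{4b_0+1}\le d^{O(d/\eta)}$.

Suppose $S\le N^{d-\eta}$. Since $d\gamma\le\eta b/2$,
\[ \log S\le(d-\eta)(b+\gamma)m\le n-\eta bm/2, \]
and so $2^n/S\ge N^{\eta/4}$. Moreover $D/n\ge1/(2d^2b^2)\ge1/(32d^2b_0^2)$. Theorem~\ref{thm:poly} now gives $t\ge\frac14N^{2\delta}>N^\delta$ for large $N$, where
\[ \delta=\frac{\eta}{480\,(32d^2b_0^2)^2}.\qedhere \]
\end{proof}

In each application below there are $N^{O(1)}$ queries, so Lemma~\ref{lem:linear} loses only a factor $O(\log N)$ in space and time. We leave a polynomial margin in the space bound and decrease $\delta$ to absorb this factor. It therefore suffices to treat linear data structures.

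\section{Halfspace Range Searching}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
We may assume $\eta\le1$. Take the instance of Theorem~\ref{thm:inc} with parameters $d$ and $\eta/2$, and map its points into $\R^d$ by $\sigma_1$.

The algebraic integer $\ell_X(Y)-V$ has height at most $2h$. If it is nonzero, then \eqref{eq:norm} gives
\[ |\sigma_1(\ell_X(Y)-V)|\ge\tau,\qquad\text{where }\tau=(2h)^{-m}=N^{-O(1)}. \]
For each query $X$, consider the two halfspaces
\[ \Big\{(y,v)\in\R^{d-1}\times\R\ :\ \sum_{i<d}\sigma_1(X_i)\,y_i+\sigma_1(X_d)-v\ \ge\ \pm\tau/2\Big\}. \]
The points in the larger halfspace but not the smaller are exactly those incident to $X$. All coordinates and coefficients are bounded by $h$, and every inequality holds or fails by a margin of at least $\tau/2$. So we may round to $O(\log N)$ bits without changing which points lie in which halfspaces.

Each row of the incidence matrix is thus the difference of two rows of the halfspace matrix. A linear data structure for the halfspaces with query time $t$ gives one for the incidences with the same space and query time $2t$. Now apply Theorem~\ref{thm:inc}.
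\end{proof}

\section{Max Inner Product and Subset Queries}\label{sec:subset}

To get a gap we use all $m$ embeddings. For a query $X$, a point $(Y,V)$ and $j\in[m]$, define two vectors in $[-h,h]^{d+1}$:
\[ a_j=\big(\sigma_j(X_1),\dots,\sigma_j(X_d),-1\big),\qquad b_j=\big(\sigma_j(Y_1),\dots,\sigma_j(Y_{d-1}),1,\sigma_j(V)\big). \]
They satisfy
\begin{equation}\label{eq:test}
\langle a_j,b_j\rangle=\sigma_j\big(\ell_X(Y)-V\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:subset}]
Use Theorem~\ref{thm:inc} with $d=2\lceil C\rceil+2$ and $\eta=d/2$. Let $\tilde b_j$ be $b_j$ with each entry rounded to the nearest multiple of $1/(4(d+1)h)$. The rounded vectors lie in an alphabet $\Sigma$ of constant size, and rounding changes \eqref{eq:test} by at most $1/8$. Say that $X$ \emph{accepts} a symbol $z\in\Sigma$ at position $j$ if $|\langle a_j,z\rangle|\le1/4$.

\begin{description}
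\item[Completeness] If $\ell_X(Y)=V$, then $X$ accepts $\tilde b_j$ at every position $j$.
\item[Soundness] Otherwise, let $\phi$ be the fraction of positions with $|\langle a_j,b_j\rangle|>1/2$. At each of these positions $X$ rejects $\tilde b_j$. By \eqref{eq:norm}, we have $1\le(2h)^{\phi m}2^{-(1-\phi)m}$, so $\phi\ge1/\log(4h)$.
\end{description}

We now repeat the test and encode it by sets, as in~\cite{ARW17}. Let $R=\lfloor\log N/(\log\log N)^2\rfloor$. The universe is $([m]\times\Sigma)^R$, which has size $N^{o(1)}$. The data set of $(Y,V)$ is $\{(j,\tilde b_j):j\in[m]\}^R$, which has size $k=m^R$. The query set of $X$ is $\{(j,z):X\text{ accepts }z\text{ at }j\}^R$.

An incident pair gives containment. Any other pair has intersection at most
\[ k\big(1-1/\log(4h)\big)^R=k/2^{(\log N)^{1-o(1)}}. \]
So for large $N$ the containment matrix equals the incidence matrix. By Theorem~\ref{thm:inc}, it needs polynomial query time even with space $N^{C+1}$.
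\end{proof}

\section{Approximate Near Neighbors}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Use Theorem~\ref{thm:inc} with $\eta=d/2$, so that $h\le d^{O(1)}$. We choose $d$ below. Take $a_j$ and $b_j$ as in Section~\ref{sec:subset}, and put $\Gamma=(d+1)h^2$.

Map a query to the concatenation of the vectors $a_j\otimes a_j$, and a point to the concatenation of the vectors $-b_j\otimes b_j$. Both have squared norm at most $m\Gamma^2$. Add one coordinate used only by queries and one used only by points, so that all squared norms equal $m\Gamma^2$. The dimension is $m(d+1)^2+2$.

By \eqref{eq:test}, the squared distance between a query and a point is
\[ 2m\Gamma^2+2\sum_{j=1}^m\sigma_j\big(\ell_X(Y)-V\big)^2. \]
For an incident pair the sum is zero. For any other pair it is at least $m$, by \eqref{eq:norm} and the AM--GM inequality. So incident pairs are at distance $r=\sqrt{2m}\,\Gamma$, and all other pairs are at distance at least
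\[ r\sqrt{1+\Gamma^{-2}}>r\Big(1+\frac1{3\Gamma^2}\Big). \]

Since $\Gamma\le d^{O(1)}$, for small $\eps$ we can choose $d=(1/\eps)^{\Omega(1)}$ with $\eps\le1/(3\Gamma^2)$. The only valid answer to a {\sc $(1+\eps)$-Ball-Sum} query is then the total weight of the incident points. By Theorem~\ref{thm:inc} and Lemma~\ref{lem:linear}, space $N^{d/3}$ forces polynomial query time.
\end{proof}

\end{document}
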